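\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Adv}{\textsc{Advance}}
\newcommand{\Room}{\textsc{Room}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lft}{\operatorname{left}}
\newcommand{\rgt}{\operatorname{right}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\bt}{\operatorname{bottom}}

\title{Randomized local routing among rectangular obstacles\\ with a subpolynomial competitive ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a randomized local routing algorithm that reaches a target in the plane among unknown axis-parallel rectangular obstacles. The expected length of its path is at most $2^{O(\sqrt{\log n})}$ times the length of the shortest path. Here $n$ is the number of obstacles or, if all obstacles have sides of length at least~1, the distance from the source to the target. In the latter, classical setting, the best possible deterministic ratio is $\Theta(\sqrt n)$, and the best previous randomized ratio was $O(n^{4/9}\log n)$ (SODA 1996). Thus randomization removes the polynomial price of routing without a map.

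As a consequence, we obtain a randomized 1-local routing algorithm with the same ratio on every $n$-vertex subdivision of a rectangle into rectangles. On these graphs, every deterministic 1-local algorithm has a ratio that is polynomial in~$n$.
\end{abstract}

\section{Introduction}

How much is lost when a route has to be found without a map? A routing algorithm is \emph{local} if it knows the position of its target, but learns about its surroundings only by moving through them. Its \emph{competitive ratio} is the worst-case ratio between the length of the path that it follows and the length of the shortest path. For several graphs defined on points in the open plane, the loss is a small constant. Bose and Morin~\cite{BM04} proved this for the Delaunay triangulation. Bose, Fagerberg, van Renssen and Verdonschot~\cite{BFRV15} found the exact price of locality on the half-$\theta_6$-graph: it always contains a path of at most twice the Euclidean distance, while the best deterministic local algorithm guarantees $5/\sqrt3$ times this distance.

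Obstacles change the picture. Papadimitriou and Yannakakis~\cite{PY91} considered axis-parallel rectangular obstacles with sides of length at least~1. They showed that every deterministic algorithm has competitive ratio $\Omega(\sqrt n)$, where $n$ is the distance to the target. This holds even in the \emph{wall problem}, where the target is an entire vertical line. Their construction became the standard lower bound in geometric routing. Adaptations of it rule out deterministic $o(\sqrt n)$-competitive routing on $n$-vertex triangulations~\cite{BM04} and on the constrained $\theta_6$-graph~\cite{BFRV17}. Blum, Raghavan and Schieber~\cite{BRS97} gave a matching deterministic $O(\sqrt n)$ upper bound among rectangles, both for a wall and for a point target, and asked whether randomization helps. Berman, Blum, Fiat, Karloff, Ros\'en and Saks~\cite{BBFKRS96} showed that it does, by achieving the ratio $O(n^{4/9}\log n)$. To the best of our knowledge, this bound has not been improved since 1996. On the other side, Karloff, Rabani and Ravid~\cite{KRR94} proved a lower bound of $\Omega(\log\log n)$ for randomized algorithms.

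This leaves a basic question open: is a polynomial loss inherent in routing locally among rectangles? We show that it is not. Our main result is a randomized algorithm with competitive ratio $2^{O(\sqrt{\log n})}$, which is $O(n^\varepsilon)$ for every $\varepsilon>0$. It handles both walls and point targets. It also works for rectangles of arbitrary sizes, in which case $n$ is the number of obstacles. The algorithm only needs to sense whether it can move in each of the four axis directions. This allows us to run it as a 1-local algorithm on plane graphs with rectangular faces, such as meshes with rectangular holes, where deterministic algorithms still lose a polynomial factor. The improvement is asymptotic, as our constants are large, and we do not settle whether a polylogarithmic ratio is possible.

The algorithm divides a horizontal strip into lanes, one of which contains the relevant part of the shortest path. It treats the lanes as the arms of a bandit problem and handles each lane recursively. The difficulty is that a lane cannot be judged by the progress made in it, since we do not know how much progress is possible. We get around this by letting two independently chosen lanes race from the same point. By symmetry, the second lane fails to win at least half of the time. The correct lane, however, usually wins, unless the race has already carried us past a substantial part of the shortest path. A learning algorithm cannot stay behind a fixed arm for long, so the races must make progress.

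Several ingredients come from earlier work. Recursion on nested regions is standard for metrical task systems~\cite{BBBT97}, where the algorithm sees the cost of every state. Our update rule and its potential function are those of the minimax bandit algorithm of Audibert and Bubeck~\cite{AB09}, in the form of Audibert, Bubeck and Lugosi~\cite{ABL14}. Learning from comparisons between two arms is known as the dueling bandits problem~\cite{YBKJ12}. The step from a wall to a point target follows Blum et al.~\cite{BRS97}, who reduce it to the \emph{room problem} (see also~\cite{BBFY94}). All of our proofs are self-contained.

\section{Preliminaries}\label{sec:prelims}

An \emph{obstacle} is a closed axis-parallel rectangle $R$ with non-empty interior, possibly unbounded. We write $\lft(R)$, $\rgt(R)$, $\bt(R)$ and $\tp(R)$ for the coordinates of its sides. A \emph{scene} consists of a finite set of obstacles with pairwise disjoint interiors, a source point $s$, and a target $t$. The target is either a point or a vertical line, called a \emph{wall}. A point is \emph{free} if it does not lie in the interior of an obstacle. In particular, as in~\cite{BRS97}, one can pass between obstacles that touch. We assume that a free path from $s$ to $t$ exists. Let $L$ be the length of the shortest such path and let $d>0$ be the Euclidean distance from $s$ to $t$, so $d\le L$. For $n\ge2$, a scene has \emph{size at most $n$} if at least one of the following holds:
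\begin{enumerate}
\item[i)] there are at most $n$ obstacles;
\item[ii)] all sides of all obstacles have length at least~1, and $d\le n$.
\end{enumerate}

We describe our algorithm as moving a point, the \emph{robot}, parallel to the axes. The robot knows $t$ and its own position. It senses only which of the four directions are \emph{blocked} at that position, meaning that an arbitrarily short move would enter the interior of an obstacle. It has unlimited memory and computes with real numbers. Hence it can \emph{retrace} or repeat any earlier walk, at a cost equal to the length of that walk. The scene is fixed before the robot makes its random choices, and the competitive ratio refers to the expected length of its path.

An open rectangle that contains a point on a side of $R$ also meets the interior of $R$. This gives the following.

\begin{observation}\label{obs:side}
All points on the sides of an obstacle are free.
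\end{observation}

So a robot that is blocked by an obstacle can follow the side that it touches. It recognizes the corner as the first point where the direction is no longer blocked. The \emph{greedy up-right path} moves up until it is blocked, follows the bottom side of the blocking obstacle to its right end, and repeats. Greedy paths for the other combinations of a vertical and a horizontal direction are defined in the same way. A greedy path is monotone in both coordinates, so its length is the $L_1$-distance between its endpoints.

\section{Routing among rectangles}\label{sec:routing}

In this section, we prove our main result.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, in every scene of size at most $n$, reaches the target along a path of expected length at most $2^{O(\sqrt{\log n})}\cdot L$. The algorithm does not need to know $n$ or~$L$.
\end{theorem}

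We first describe the algorithm in terms of two parameters, an integer $k\ge1$ and a length $\ell>0$. Throughout, let $b=2^k$. The parameters are \emph{adequate} if
\[
b^k\ge 4n\qquad\text{and}\qquad \ell\ge 3L .
\]
We show how to reach a wall in Section~\ref{sec:wall}, and how to continue to a point target in Section~\ref{sec:room}. In Section~\ref{sec:ratio}, we combine the two and remove the parameters.

\subsection{Routing to a wall}\label{sec:wall}

Suppose that the robot is at a point $A=(x_A,y_A)$ and has to reach the line $x=\omega$, where $0<\omega-x_A\le d$. Every movement to the right is cut off at this line. For $0\le j\le k$, let
\[
P_j=2\ell\cdot b^{\,j-k}\qquad\text{and}\qquad H_j=2bP_j .
\]
A \emph{level-$j$ strip} is a closed horizontal strip of height $H_j$. For $j\ge1$, we cut it into $2b$ slabs of height $P_j$. The union of two consecutive slabs is a level-$(j-1)$ strip, since $2P_j=H_{j-1}$. We call these $m=2b-1$ strips the \emph{lanes} of the level-$j$ strip. Any subset of the strip with vertical extent at most $P_j$ is contained in a lane.

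\paragraph{Routing algorithm.} We define a procedure $\Adv_j(S)$, where $S$ is a level-$j$ strip that contains the robot. The robot stays in $S$. The \emph{result} of a walk is the $x$-coordinate of the point where it ends.

In $\Adv_0(S)$, the robot moves right until it reaches the wall or is blocked by an obstacle $R$. In the latter case, it walks up the left side of $R$ until it reaches a corner or the boundary of $S$. If it finds no corner, it walks down in the same way. If it finds a corner, it follows the horizontal side of $R$ from that corner to its right end (or to the wall). Then the procedure stops.

Now let $j\ge1$, and number the lanes of $S$ as $S_1,\dots,S_m$. To make a \emph{run in lane $i$}, the robot follows the greedy up-right or down-right path towards $S_i$, until it is in $S_i$ or on the wall. If it is not on the wall, it then executes $\Adv_{j-1}(S_i)$.

The procedure $\Adv_j(S)$ maintains positive numbers $z_1,\dots,z_m$ with $\sum_i z_i^{-2}=1$. Initially, they are all equal to $\sqrt m$. Let $\eta=1/(10\sqrt m)$. The procedure performs $1400\,b$ rounds. A round that starts at a point $p$ consists of the following steps.
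\begin{enumerate}
\item Choose a lane, where lane $i$ has probability $z_i^{-2}$, and make a run in it. This run is the \emph{leader}. Retrace it to return to $p$.
\item Independently choose a lane $i$ from the same distribution, and make a run in it. This run is the \emph{challenger}. It \emph{loses} if its result is at most the result of the leader.
\item If the challenger loses, retrace it and repeat the moves of the leader. Then replace $z_i$ by $z_i+\eta z_i^2$, and subtract a common amount from all of $z_1,\dots,z_m$ to restore $\sum_i z_i^{-2}=1$.
\end{enumerate}
The common amount exists, since the sum is less than~1 after $z_i$ is increased, and it grows continuously to infinity as the smallest number approaches~0. Every run uses fresh random choices, and every recursive call starts with its own fresh numbers $z_i$. A round always ends at the larger of the two results. In particular, it never ends to the left of its starting point.

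To route to the wall, the robot executes $\Adv_k(S)$, where $S$ is the level-$k$ strip centered on the line $y=y_A$.

\paragraph{Length of the path.} The distance travelled can be bounded for all scenes and all random choices.

\begin{lemma}\label{lem:length}
If $\Adv_j(S)$ starts at $x$-coordinate $x$ and has result $X$, then the robot travels at most $5^j(X-x)$ horizontally and at most $14000^j\,bH_j$ vertically.
\end{lemma}
\begin{proof}
For $j=0$, the robot travels $X-x$ horizontally and at most $2H_0\le bH_0$ vertically. Let $j\ge1$. In one round, the robot traverses the leader at most three times and the challenger at most twice. By induction, the horizontal length of either run is at most $5^{j-1}$ times the distance by which it advances. This distance is at most the advance of the round, so summing over the rounds gives the first bound. The vertical length of a run is at most $H_j+14000^{j-1}bH_{j-1}\le 2\cdot14000^{j-1}H_j$. Multiplying by $5\cdot1400\,b$ gives the second bound.
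\end{proof}

\paragraph{Progress.} We now assume that the scene has size at most $n$, that $b^k\ge4n$, and that there is a free polygonal path $\sigma$ of length at most $\ell$ from $A$ to a point on the wall. The following notions are used only in the analysis.

For $x\in[x_A,\omega)$, let $(x,f(x))$ be the last point of $\sigma$ with first coordinate $x$, and let $\lambda(x)$ be the length of $\sigma$ up to this point. From there on, $\sigma$ stays strictly to the right of $x$. Hence $\lambda$ is non-decreasing, and
\begin{equation}\label{eq:gap}
\text{no obstacle $R$ has }\ \lft(R)\le x<\rgt(R)\ \text{ and }\ \bt(R)<f(x)<\tp(R).
\end{equation}

Next, we fix a set $Z$ of at most $n$ real numbers with the following property: for every obstacle $R$ with $x_A\le\lft(R)$ and $\rgt(R)<\omega$, the interval $(\lft(R),\rgt(R)]$ contains an element of $Z$. If there are at most $n$ obstacles, we take the numbers $\rgt(R)$ for these obstacles. Otherwise all obstacles have width at least~1, and we take those of $x_A+1,x_A+2,\dots$ that are less than $\omega$. We measure progress by
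\[
V(x)=\lambda(x)+2P_0\cdot\bigl|Z\cap(-\infty,x]\bigr| .
\]
This function is non-decreasing. For $x_A\le x\le x'<\omega$, it satisfies
\begin{equation}\label{eq:V}
|f(x')-f(x)|\ \le\ V(x')-V(x)\ \le\ \ell+2P_0n\ \le\ 2\ell\ =\ P_k ,
\end{equation}
where the last inequality uses $P_0=2\ell/b^k$ and $b^k\ge4n$.

The next lemma is the core of the proof. Note that the robot is not assumed to start on $\sigma$.

\begin{lemma}\label{lem:progress}
Let $x_A\le x\le x^*<\omega$, and let $S$ be a level-$j$ strip that contains $(x',f(x'))$ for all $x'\in[x,x^*]$. Suppose that $V(x^*)-V(x)\le P_j$. If $\Adv_j(S)$ is started at any free point of $S$ with first coordinate $x$, then its result is greater than $x^*$ with probability at least $9/10$.
\end{lemma}
\begin{proof}
We use induction on $j$.

\textbf{Base case:} If the robot is not blocked at a first coordinate in $[x,x^*]$, we are done. Otherwise, it is blocked by an obstacle $R$ with $\lft(R)\in[x,x^*]$. The point of $\sigma$ at height $f(\lft(R))$ lies in $S$, and by~\eqref{eq:gap} this height is not strictly between $\bt(R)$ and $\tp(R)$. The robot also lies in $S$, and its height is strictly between them. So one of the left corners of $R$ lies in $S$, and the result is $\min\{\rgt(R),\omega\}$. If $\rgt(R)<\omega$, then $(\lft(R),\rgt(R)]$ contains an element of $Z$. The interval $(x,x^*]$ contains none, since $V(x^*)-V(x)<2P_0$. Hence $\rgt(R)>x^*$, and in both cases the result exceeds $x^*$.

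\textbf{Induction step:} By~\eqref{eq:V}, the values of $f$ on $[x,x^*]$ differ by at most $P_j$. So there is a lane $S_g$ that contains $(x',f(x'))$ for all $x'\in[x,x^*]$. The index $g$ does not depend on the random choices made in this call.

Let $x_r$ be the first coordinate of the point where round $r$ starts, and let $X_r$ be the result of its leader. Then $x_r\le X_r\le x_{r+1}$. Round $r$ is \emph{live} if $x_r\le x^*$. The live rounds form an initial segment of all rounds, and we denote their number by $\tau$. A live round is \emph{calm} if
\[
X_r\le x^*\qquad\text{and}\qquad V(X_r)-V(x_r)\le P_{j-1}.
\]
At most one live round has $X_r>x^*$. For the other live rounds, the intervals $(x_r,X_r]$ are disjoint subsets of $(x,x^*]$, and $V$ increases by at most $P_j=bP_{j-1}$ over this interval. So fewer than $b$ of them fail to be calm. In total, \emph{at most $b$ live rounds are not calm}.

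We use the potential
\[
\Phi=z_g+\sum_{i=1}^m\frac1{z_i}.
\]
It is always positive, and initially it equals $2\sqrt m$. Consider a live round $r$, and condition on everything that happened before it. Let $\pi_i=z_i^{-2}$ be the current probabilities. Given the leader, let $q_i$ be the probability that a challenger in lane $i$ loses. We need three facts.

First, the results of the leader and the challenger are independent and identically distributed. So the challenger loses with probability at least $1/2$. Taking the expectation over the leader, this says
\begin{equation}\label{eq:half}
\E\Bigl[\sum_i\pi_iq_i\Bigr]\ge\frac12 .
\end{equation}

Second, if the leader makes the round calm, then $q_g\le1/10$. Indeed, the greedy path of a run in lane $g$ ends at some first coordinate $\tilde x\ge x_r$. If $\tilde x>X_r$, the run does not lose. Otherwise, the robot is in $S_g$ and not on the wall. The induction hypothesis then applies to $S_g$ and the interval $[\tilde x,X_r]$, so the result exceeds $X_r$ with probability at least $9/10$. Writing $\beta_r$ for the conditional probability that the round is not calm, we get
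\begin{equation}\label{eq:good}
\E[q_g]\le\frac1{10}+\frac9{10}\,\beta_r .
\end{equation}

Third, we bound the change in $\Phi$. There is no change unless the challenger loses. Suppose that it loses in lane $i$. Since $1/(1+u)\le1-u+u^2$ for $u\ge0$, increasing $z_i$ changes $1/z_i$ by
\[
\frac1{z_i(1+\eta z_i)}-\frac1{z_i}\ \le\ -\eta+\eta^2z_i .
\]
If $i=g$, it also increases the term $z_g$ by $\eta z_g^2=\eta/\pi_g$. Subtracting the common amount does not increase $\Phi$: as all numbers decrease at unit rate, the derivative of $\Phi$ is $-1+\sum_iz_i^{-2}$, which is at most~0 until the process stops. Therefore, given the leader, the expected change in $\Phi$ is at most
\[
\eta q_g-\eta\sum_i\pi_iq_i+\eta^2\sum_i\pi_iz_i\ \le\ \eta\Bigl(q_g-\sum_i\pi_iq_i+\frac1{10}\Bigr).
\]
Here we used $\sum_i\pi_iz_i=\sum_i\sqrt{\pi_i}\le\sqrt m$.

Combining this with~\eqref{eq:half} and~\eqref{eq:good}, the expected change in $\Phi$ during a live round is at most $\eta\,(-\frac3{10}+\frac9{10}\beta_r)$. Whether a round is live is determined before it starts, so we may sum this bound over the live rounds. The expected sum of the $\beta_r$ is the expected number of live rounds that are not calm, which is at most $b$. As $\Phi$ is still positive after the last live round,
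\[
0\ \le\ 2\sqrt m+\eta\Bigl(-\frac3{10}\,\E[\tau]+\frac9{10}\,b\Bigr).
\]
Since $2\sqrt m/\eta=20m<40b$, this gives $\E[\tau]<140\,b$. If the result of $\Adv_j(S)$ is at most $x^*$, then all $1400\,b$ rounds are live. By Markov's inequality, this has probability at most $1/10$.
\end{proof}

\begin{lemma}[Upper bound for routing to a wall]\label{lem:wall}
Suppose that the scene has size at most $n$, that $b^k\ge4n$, and that there is a free polygonal path of length at most $\ell$ from $A$ to the wall. Then $\Adv_k(S)$ ends on the wall with probability at least $9/10$. The robot travels at most $5\cdot56000^k\,\ell$, and its height always differs from $y_A$ by at most $2b\ell$.
\end{lemma}
\begin{proof}
The strip $S$ has height $H_k=4b\ell$ and is centered on $A$, so it contains $\sigma$. By~\eqref{eq:V}, Lemma~\ref{lem:progress} applies to $[x_A,x^*]$ for every $x^*<\omega$. Letting $x^*$ increase to $\omega$ shows that the result equals $\omega$ with probability at least $9/10$. By Lemma~\ref{lem:length}, the robot travels at most $5^k\ell+14000^k\cdot4b^2\ell$. Substituting $b^2=4^k$ gives the bound.
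\end{proof}

\subsection{Routing from a staircase}\label{sec:room}

Reaching the vertical line through a point target is not enough, since obstacles may block the way along this line. The remaining step is deterministic. It is a version of the recursive room algorithm of Blum et al.~\cite{BRS97}. We give the details because we allow arbitrarily small obstacles.

Let $c=(x_c,y_c)$ be a point, not necessarily free. A \emph{staircase for $c$} is a free axis-parallel path $\Gamma$ from a point $(x_c-w,y_c)$ to a point $(x_c,y_c+h)$ along which both coordinates are non-decreasing. We call $w\ge0$ its \emph{width}, $h\ge0$ its \emph{height}, and $[x_c-w,x_c]\times[y_c,y_c+h]$ its \emph{box}. We will use the fact that, inside a rectangle, any path from the left to the right side meets any path from the bottom to the top side.

Suppose that the robot is on a known staircase for the target, of width $w_0$ and height $h_0$. Let $w_j=w_0/b^j$ and $h_j=h_0/b^j$. We define a procedure $\Room_j(c,\Gamma)$ for $0\le j\le k$. It is called with the robot on a known staircase $\Gamma$ for $c$, of width $w\le w_j$ and height $h\le h_j$. It ends at $c$ if $c$ is free. Otherwise it ends at the upper left corner of the obstacle that contains $c$ in its interior. In both cases, the robot stays in the box of $\Gamma$. For ease of description, we translate so that $c=(0,0)$. If $w=0$ or $h=0$, then $c$ lies on $\Gamma$, and the robot simply walks there.

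\paragraph{Routing algorithm at the last level.} In $\Room_k(c,\Gamma)$, the robot walks to $(-w,0)$ and moves right towards $c$. Suppose that it is blocked by an obstacle $R$ before it reaches $c$. Just to the right of $\lft(R)$, the staircase has a height in $[0,h]$ and avoids the interior of $R$. Since $\bt(R)<0$, this gives $\tp(R)\le h$. So the upper left corner of $R$ lies in the \emph{half-open box} $[-w,0)\times(0,h]$.

The robot walks to this corner and follows the top side, stopping at $x=0$ if it gets there. If $\rgt(R)\le0$, it walks down the right side to height~0 and continues towards $c$. Otherwise $c$ lies in the interior of $R$, and the robot returns to the corner and stops. The total distance is $O(w+h)$, plus at most $2h$ for each blocking obstacle.

\paragraph{Routing algorithm at the other levels.} For $j<k$, the robot repeats the following three steps while $w>0$ and $h>0$. Let
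\[
c'=(x',y'),\qquad\text{where } x'=\min\{0,\,-w+w_{j+1}\}\ \text{ and }\ y'=\max\{0,\,h-h_{j+1}\}.
\]
Call a point of the box \emph{useful} if its first coordinate is at least $x'$ and its second is at most $y'$.

\begin{enumerate}
\item \emph{Reach a useful point.} Walk to a point of $\Gamma$ at height $y'$. If this point is not useful, let $\Gamma'$ be the part of $\Gamma$ from there to the first point with first coordinate $x'$. Then $\Gamma'$ is a staircase for $c'$ of width at most $w_{j+1}$ and height at most $h_{j+1}$. Execute $\Room_{j+1}(c',\Gamma')$.

If this ends at $c'$, the robot is at a useful point. Otherwise it is at the upper left corner of an obstacle $R$ that contains $c'$ in its interior. It follows the left and top sides of $R$ inside the box to find out which of the following applies. If $\bt(R)\ge0$, it walks along the boundary of $R$ to the useful point $(x',\bt(R))$. Otherwise, if $\rgt(R)\le0$, it walks to the useful point $(\rgt(R),y')$. If neither holds, then $c$ lies in the interior of $R$, and the procedure stops at the upper left corner of~$R$.

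\item \emph{Reach an axis.} Follow the greedy down-right path until $y=0$ or $x=0$. The robot is still at a useful point.

\item \emph{Replace the staircase.} If $y=0$, follow the greedy up-right path until it meets $\Gamma$ or the line $x=0$. This happens inside the box, since a path from the bottom to the top of the box meets $\Gamma$. The greedy path, followed by the rest of $\Gamma$ if $\Gamma$ was met, is the new staircase. If instead $x=0$, do the symmetric thing with the greedy down-left path.
\end{enumerate}

The new box is contained in the old one, and it lies in the half-plane $x\ge x'$ or in the half-plane $y\le y'$. So every iteration either decreases $w$ by at least $w_j/b$, decreases $h$ by at least $h_j/b$, or makes one of them zero. Hence there are at most $2b$ iterations. Apart from the recursive call, the robot travels $O(w_j+h_j)$ in each of them.

\begin{lemma}[Upper bound for routing from a staircase]\label{lem:room}
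Suppose that the scene has size at most $n$, that $b^k\ge4n$, and that the robot is on a known staircase $\Gamma$ for the point $t$, of width $w_0\le d$ and height $h_0$. Then $\Room_0(t,\Gamma)$ reaches $t$ along a path of length $O(4^k(w_0+h_0))$.
\end{lemma}
\begin{proof}
Since $t$ is free, the procedure ends at $t$. There are at most $(2b)^j$ calls at level $j$. If we set aside the recursive calls and the cost of blocking obstacles at the last level, each of them costs $O(b(w_j+h_j))$. The sum of these costs is
\[
\sum_{j=0}^k(2b)^j\cdot O\bigl(b^{1-j}(w_0+h_0)\bigr)=O\bigl(2^kb\,(w_0+h_0)\bigr)=O\bigl(4^k(w_0+h_0)\bigr).
\]
It remains to pay $2h_k$ for each blocking obstacle at the last level.

Suppose first that all obstacles have width at least~1 and $d\le n$. Then $w_k\le n/b^k<1$, so a call at the last level is blocked at most once. This cost is absorbed in the sum above.

Now suppose that there are at most $n$ obstacles. The half-open box of $\Gamma'$ is contained in that of $\Gamma$. It also lies in the region $x<x'$, $y>y'$, which is disjoint from all later boxes of the same call. So the half-open boxes of all calls at the last level are pairwise disjoint. An obstacle can block only the call whose half-open box contains its upper left corner, and it does so at most once. The total cost is therefore at most $2nh_k\le h_0$.
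\end{proof}

\subsection{Competitive ratio}\label{sec:ratio}

We combine the two procedures into a \emph{trial} with parameters $k$ and $\ell$. If the target is a wall, we may assume that it lies to the right of $s$. The trial is then the algorithm of Section~\ref{sec:wall} with $A=s$. If the target is a point, the trial has four steps.

\begin{enumerate}
\item Follow a greedy path from $s$ in the directions of $t$, until one coordinate agrees with that of~$t$. Let $A$ be the point reached. If $A=t$, we are done. Otherwise, after rotating the plane, $A$ lies on the horizontal line through $t$, to the left of $t$ and at distance at most $d$.

\item Route from $A$ to the vertical line through $t$, as in Section~\ref{sec:wall}. If this does not end on the line, the trial fails. Otherwise let $B$ be the point reached. After reflecting the plane, $B$ is not below~$t$.

\item Consider the rectangle with lower left corner $A$ and upper right corner $B$. Follow the greedy down-left path from $B$ to the bottom or left side of this rectangle. If it reaches the bottom side, it is a staircase for $t$. Otherwise retrace the walk back to $A$, and follow the greedy up-right path to the right or top side. If it reaches the right side, it is a staircase for $t$. In the remaining case, one greedy path connects the left and right sides, and the other connects the bottom and top sides. So they meet, and joining them at a common point gives a staircase from $A$ to $B$. Walk to this staircase.

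\item Execute $\Room_0$ for $t$ and the staircase found.
\end{enumerate}

\begin{lemma}\label{lem:trial}
There is an absolute constant $C\ge2$ such that a trial with adequate parameters travels at most $C^k\ell$, and reaches the target with probability at least $9/10$.
\end{lemma}
\begin{proof}
For a wall, this is Lemma~\ref{lem:wall}. For a point target, the first step has length at most $\sqrt2\,d$. Going back to $s$ and then along the shortest path gives a free path from $A$ to $t$ of length at most $\sqrt2\,d+L\le\ell$. So Lemma~\ref{lem:wall} applies. The second step succeeds with probability at least $9/10$ and has length $2^{O(k)}\ell$. The rectangle in the third step has width at most $d\le\ell$ and height at most $2b\ell$. This step thus costs $O(b\ell)$, plus the length of the second step. By Lemma~\ref{lem:room}, the last step reaches $t$ and has length $O(4^kb\ell)=2^{O(k)}\ell$.
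\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm works in phases $i=1,2,\dots$, and stops as soon as the robot is at the target. In phase $i$, it performs one trial for each $k=1,\dots,i$, with
\[
\ell=\frac{2^id}{k^2C^k}.
\]
A trial is abandoned if it fails, or if it would travel more than $C^k\ell=2^id/k^2$. The robot then retraces it to return to $s$. Hence phase $i$ has length at most $2\cdot2^id\sum_kk^{-2}<4\cdot2^id$.

Let $\kappa$ be the smallest positive integer with $2^{\kappa^2}\ge4n$, so $\kappa=O(\sqrt{\log n})$. Let $\iota$ be the smallest integer with $2^\iota d\ge3\kappa^2C^\kappa L$. Since $C\ge2$ and $L\ge d$, we have $\iota\ge\kappa$. So every phase $i\ge\iota$ includes a trial with $k=\kappa$, and its parameters are adequate. By Lemma~\ref{lem:trial}, this trial reaches the target with probability at least $9/10$, whatever happened before. Therefore phase $\iota+r$ is started with probability at most $10^{-r}$. The expected length of the path is at most
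\[
\sum_{i\le\iota}4\cdot2^id+\sum_{r\ge1}10^{-r}\cdot4\cdot2^{\iota+r}d\ \le\ 9\cdot2^\iota d\ \le\ 54\,\kappa^2C^\kappa L\ =\ 2^{O(\sqrt{\log n})}\cdot L .\qedhere
\]
\end{proof}

\section{Routing in rectangular subdivisions}\label{sec:graphs}

A \emph{rectangular subdivision} is a connected plane straight-line graph whose outer boundary and bounded faces are axis-parallel rectangles. Edges are weighted by their length. A routing algorithm is \emph{1-local} if it chooses the next edge using only the coordinates of the target, the current vertex and its neighbours, and a memory that travels with the message. Unlike in~\cite{BFRV15}, we do not restrict the size of this memory, in either the lower or the upper bound.

For comparison, we first restate the argument of Papadimitriou and Yannakakis~\cite{PY91} for these graphs, without optimizing the exponent.

\begin{lemma}[Lower bound for deterministic routing]\label{lem:lower}
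Every deterministic 1-local routing algorithm has competitive ratio $\Omega(n^{1/6})$ on rectangular subdivisions with at most $n$ vertices.
\end{lemma}
\begin{proof}
Let $q\ge4$ be a perfect square. Start with the unit grid on $\{0,\dots,q\}\times\{-2q^2,\dots,2q^2\}$, which has $O(q^3)$ vertices, and let $s=(0,0)$ and $t=(q,0)$. For $0\le i<q$, let $y_i$ be the height at which the message first visits the line $x=i$. If $|y_i|\le q^2$, we delete the edges between the lines $x=i$ and $x=i+1$ whose height differs from $y_i$ by less than $q$. The algorithm has not seen these edges before, so it behaves in the same way on the final graph, which is a rectangular subdivision. Either some $|y_i|$ exceeds $q^2$, or the message travels at least $q$ between its first visits to any two consecutive lines. In both cases, it travels at least $q^2$.

Fewer than $2q^2$ edges are deleted, so one of the rows $1,\dots,q^{3/2}$ loses fewer than $2\sqrt q$ edges. Each of these can be bypassed at an extra cost of at most $2q$. This row therefore yields a path from $s$ to $t$ of length at most $2q^{3/2}+q+4q^{3/2}\le7q^{3/2}$. The ratio is at least $\sqrt q/7$.
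\end{proof}

\begin{theorem}\label{thm:graphs}
There is a randomized 1-local routing algorithm with competitive ratio $2^{O(\sqrt{\log n})}$ on all rectangular subdivisions with $n$ vertices.
\end{theorem}
\begin{proof}
We turn each bounded face into an obstacle. There are at most $n$ of them, since their lower left corners are distinct vertices. We add four unbounded obstacles: the half-planes above and below the subdivision, and the two half-strips to its left and right. The resulting scene has size at most $n+4$. Its free points are the points of the graph, together with four horizontal rays that start at the outer corners. So $L$ is the length of the shortest path in the graph.

The message simulates the robot of Theorem~\ref{thm:main}, and is always held at the vertex that the robot visited most recently. From there, it knows the unblocked directions at every point that the robot can reach before visiting another vertex. In the interior of an edge or a ray, these are the two directions along it. At a vertex, they are the directions of the incident edges, together with the direction of the ray at an outer corner. The outer corners can be recognized locally, as they are the only vertices with exactly two edges that form a right angle.

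When the robot arrives at a different vertex, it has traversed an entire edge, and the message follows this edge. Thus the message travels no further than the robot, and the bound follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusions}

We showed that a randomized local algorithm can route among axis-parallel rectangles with competitive ratio $2^{O(\sqrt{\log n})}$, where only polynomial ratios were known before. The same ratio holds on rectangular subdivisions. In both settings, deterministic algorithms necessarily lose a polynomial factor.

The main open problem is whether a polylogarithmic ratio is possible. Our bound balances a constant factor lost on each level of the recursion against a factor that is polynomial in the number of lanes. Improving it substantially seems to require races whose overhead does not multiply across levels, and we do not know how to arrange this.

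Two further questions concern routing in graphs. Our algorithm stores its walks in order to retrace them. Can a subpolynomial ratio be achieved with only a few words of memory? And does the method extend to the constrained $\theta_6$-graph with axis-parallel constraints, where the message cannot follow horizontal and vertical lines exactly?

\end{document}
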